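\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\e}{\varepsilon}

\title{The reduced $C^*$-algebra of $\SL_7(\Z)$\\ is not matricial field}
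\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that finite dimensional approximate unitary representations of $\SL_7(\Z)$, in the operator norm sense, always have almost $\SL_3(\Z)$-invariant unit vectors. It follows that for $n\geq7$ the reduced $C^*$-algebra of $\SL_n(\Z)$ is not MF in the sense of Blackadar and Kirchberg. In particular, the reduced $C^*$-algebra of a residually finite group need not be MF.
\end{abstract}

\section{Statement of results}

For a commutative ring $R$, let $L(R)\cong\SL_3(R)\ltimes R^3$ be the subgroup of $\SL_7(R)$ formed by the block matrices
\[
\begin{pmatrix} g&0&v\\ 0&I_3&0\\ 0&0&1\end{pmatrix},\qquad g\in\SL_3(R),\ v\in R^3 .
\]
An \emph{asymptotic representation} of a discrete group $\Gamma$ is a sequence of maps $\pi_j:\Gamma\to\U(\C^{d_j})$ into unitary groups, with $1\le d_j<\infty$, such that
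\[
\|\pi_j(\gamma\gamma')-\pi_j(\gamma)\pi_j(\gamma')\|\to0\qquad\text{for all }\gamma,\gamma'\in\Gamma
\]
in operator norm. Our main result is the following.

\begin{thm}\label{thm:main}
For every asymptotic representation $(\pi_j)$ of $\SL_7(\Z)$ there are unit vectors $v_j\in\C^{d_j}$ such that $\|\pi_j(\gamma)v_j-v_j\|\to0$ for all $\gamma\in L(\Z)$.
\end{thm}

The theorem is aimed at the following notion of Blackadar and Kirchberg \cite{BK}.

\begin{defn}
A separable $C^*$-algebra is \emph{matricial field} (MF) if, for some sequence $(d_j)$, it embeds into
\begin{equation}\label{eq:corona}
\prod_j\Mat_{d_j}(\C)\Big/\bigoplus_j\Mat_{d_j}(\C),
\end{equation}
the algebra of bounded sequences modulo those that tend to zero in norm.
\end{defn}

\begin{cor}\label{cor:main}
For $n\geq7$, $C^*_r(\SL_n(\Z))$ is not MF. More generally, if a group $\Gamma'$ contains a copy of a finite index subgroup of $\SL_7(\Z)$, then every $*$-homomorphism from $C^*_r(\Gamma')$ to an algebra of the form \eqref{eq:corona} is zero.
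\end{cor}

To our knowledge these are the first residually finite groups whose reduced $C^*$-algebras are shown not to be MF. The corollary covers every arithmetic subgroup of an almost $\Q$-simple algebraic group of $\Q$-rank at least $7$, for instance $\mathrm{Sp}_{2g}(\Z)$ with $g\ge7$. Indeed, by \cite[Thm.~7.2]{BT} such an algebraic group receives a $\Q$-morphism from $\SL_7$ with central kernel. Note also that $C^*_r(\SL_7(\Z))$ is simple with a unique trace \cite{BCH} and is exact \cite{GHW}, and that its trace is hyperlinear by residual finiteness. So this algebra has matrix models in the normalized Hilbert--Schmidt norm, but none in the operator norm.

The closest earlier result is due to Magee and de la Salle \cite{MS}. They showed that every finite dimensional unitary representation of $\SL_4(\Z)$ has a non-zero $\SL_2(\Z)$-invariant vector. Hence $\SL_4(\Z)$ is not \emph{purely} matricial field: no embedding of its reduced $C^*$-algebra into \eqref{eq:corona} comes from true representations. They raised the question whether $C^*_r(\SL_n(\Z))$ is MF for $n=3,4$, and we know of no earlier answer for any $n\geq3$. Their proof starts from the congruence subgroup property, which says nothing about maps that are only approximately multiplicative.

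The reduced $C^*$-algebra is known to be MF for free groups \cite{HT}, amenable groups \cite{TWW}, right-angled Artin groups \cite{MT}, and many amalgams and graph products \cite{GKMP}. In the other direction, the existence of stably finite $C^*$-algebras that are not MF follows from \cite{JNVWY}. More recently, Kazhdan projections have been used to find groups that do not even embed in the unitary group of \eqref{eq:corona}; see \cite[Appendix~A]{FSS} and the references there. Such groups cannot be residually finite. Property (T) as an obstruction to norm approximation goes back to Wassermann \cite{Was}. Ozawa's proof that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal \cite{Oz} compares Kazhdan projections along an arbitrarily long chain of bounded steps, and Proposition~\ref{prop:move} below is in a similar spirit.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose that $\varphi$ is a non-zero $*$-homomorphism. Lift $\varphi(1)$ to a sequence of projections, compress by them, and discard the indices where they vanish. This makes $\varphi$ unital. If $\Gamma_0\le\Gamma'$ has index $k$ in $\SL_7(\Z)$, induction embeds $C^*_r(\SL_7(\Z))$ unitally into $\Mat_k(C^*_r(\Gamma_0))\subset\Mat_k(C_r^*(\Gamma'))$. So we may assume $\Gamma'=\SL_7(\Z)$.

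Unitaries in \eqref{eq:corona} lift to sequences of unitaries, and lifting each $\varphi(\gamma)$ gives an asymptotic representation $(\pi_j)$. Let $s,t\in L(\Z)$ freely generate a free group, and put $z=s+s^{-1}+t+t^{-1}$. Theorem~\ref{thm:main} and Kesten's formula give
\[
4=\lim_j\|\pi_j(z)\|=\|\varphi(z)\|\le\|z\|_{C^*_r(\SL_7(\Z))}=2\sqrt3,
\]
which is absurd.
\end{proof}

We do not know whether $C^*_r(\SL_n(\Z))$ is MF for $3\le n\le6$. Our argument needs the subgroup with almost invariant vectors to have property (T), which rules out $\SL_2(\Z)$. For the subgroup $\SL_3(\Z)\ltimes\Z^3$, the number seven in Theorem~\ref{thm:main} is optimal (Example~\ref{ex:six}).

\section{Proofs of results}

Write $\Gamma=\SL_7(\Z)$, $G=\SL_7(\R)$ and $L=L(\R)$. Fix an asymptotic representation $(\pi_j)$ of $\Gamma$. We may assume $\pi_j(e)=1$. The Hilbert--Schmidt norm $\|\cdot\|_2$ is never normalized. Theorem~\ref{thm:main} follows at once from the next three propositions.

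\begin{prop}\label{prop:true}
There are irreducible finite dimensional unitary representations $\rho_j:\Gamma\to\U(\HH_j)$ and operators $T_j:\HH_j\to\C^{d_j}$ such that $\|T_j\|_2=1$ and
\[
\|\pi_j(\gamma)T_j-T_j\rho_j(\gamma)\|_2\to0\qquad\text{for all }\gamma\in\Gamma.
\]
\end{prop}

\begin{prop}\label{prop:descent}
Let $\rho_j$ be as in Proposition~\ref{prop:true}. If each $\rho_j$ has a non-zero $L(\Z)$-invariant vector, then $(\pi_j)$ satisfies the conclusion of Theorem~\ref{thm:main}.
\end{prop}

\begin{prop}\label{prop:finite}
In every non-zero finite dimensional unitary representation of $\Gamma$, the group $L(\Z)$ fixes a non-zero vector.
\end{prop}

Proposition~\ref{prop:descent} is the central point. The $L(\Z)$-invariant vectors may occupy a proportion of $\HH_j$ that is far smaller than the error in Proposition~\ref{prop:true}, so one cannot simply apply $T_j$ to them.

Our tool is an integer that counts the almost invariant sections of the bundle induced by $\pi_j$, over a measure on $G/\Gamma$ invariant under a subgroup with property (T). In \S\S\ref{sec:sections}--\ref{sec:move} we define this integer and show that it is unchanged when the measure is translated by a bounded element of the normalizer of the subgroup. Because it is an integer, the translation can be repeated any number of times with no accumulation of errors. We then proceed as follows.

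\begin{description}
\item[Step 1:] We translate the diagonal measure on $(G/\Gamma)^2$ until it equidistributes. In the limit we find an exact finite dimensional cocycle for $\SL_6(\Z)$.
\item[Step 2:] We extend this cocycle to $G$ acting on the first factor.
\item[Step 3:] We deduce Proposition~\ref{prop:true}.
\item[Step 4:] We translate the closed $L$-orbit until it equidistributes at the level of $\rho_j$. There the Hilbert--Schmidt estimate is enough to produce an almost invariant section. Translating back proves Proposition~\ref{prop:descent}.
\item[Step 5:] We prove Proposition~\ref{prop:finite}, which is a statement about finite groups.
\end{description}

We use three standard facts. Every finite dimensional unitary representation of $\Gamma$ factors through some $\SL_7(\Z/N\Z)$ (a consequence of \cite{BMS}; compare \cite[\S2]{MS}). For $k\geq3$ the groups $\SL_k(\Z)$, $\SL_k(\R)\ltimes\R^k$ and $\SL_k(\Z)\ltimes\R^k$ have property (T) \cite[\S\S1.4, 1.7]{BHV}. The action of $G$ on $G/\Gamma$ is mixing, by the Howe--Moore theorem \cite[\S2.2]{Zim}; in particular, infinite subgroups of $\Gamma$ act ergodically on $G/\Gamma$ and on $(G/\Gamma)^2$.

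Let $\e_{il}$ be the matrix units and $e_{il}(t)=I+t\e_{il}$. Let $h_{il}(u)$ be the diagonal matrix with $u$ in place $i$, $u^{-1}$ in place $l$, and ones elsewhere. Whenever $u=1+st$ is invertible,
\begin{equation}\label{eq:elem}
e_{il}(s)\,e_{li}(t)=e_{li}(t/u)\,h_{il}(u)\,e_{il}(s/u).
\end{equation}

\subsection{Counting almost invariant sections}\label{sec:sections}

Let $H$ be a second countable locally compact group. An \emph{$H$-system} $\sS=(\Omega,\nu,\alpha)$ consists of an ergodic measure preserving action of $H$ on a standard probability space $(\Omega,\nu)$, and a Borel map $\alpha:H\times\Omega\to\U(V)$, where $V$ is a finite dimensional Hilbert space. It defines unitaries $U(h)$ on $L^2(\sS)=L^2(\Omega,\nu;V)$ by
\[
(U(h)f)(hx)=\alpha(h,x)f(x).
\]
We do not require $\alpha$ to be a \emph{cocycle}, that is, to satisfy $\alpha(gh,x)=\alpha(g,hx)\alpha(h,x)$ almost everywhere for all $g,h$.

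A sequence of systems $(\sS_j)$ is \emph{asymptotically flat} if for every compact $C\subset H$,
\[
\sup_{g,h\in C}\int\|\alpha_j(gh,x)-\alpha_j(g,hx)\alpha_j(h,x)\|\,d\nu_j(x)\to0 .
\]
A bounded sequence $f_j\in L^2(\sS_j)$ is \emph{asymptotically invariant} if $\|U_j(h)f_j-f_j\|\to0$ uniformly on compact subsets of $H$. It is \emph{equi-integrable} if $\sup_j\sup_{\nu_j(B)\le t}\|1_Bf_j\|\to0$ as $t\to0$. If $(\sS_j)$ is asymptotically flat and $(f_j)$ is equi-integrable, then by Markov's inequality
\begin{equation}\label{eq:mult}
\sup_{g,h\in C}\|U_j(g)U_j(h)f_j-U_j(gh)f_j\|\to0\qquad\text{for every compact }C\subset H.
\end{equation}

Suppose from now on that $H$ has property (T). Fix a symmetric, compactly supported, absolutely continuous probability measure $m$ on $H$ and $\theta\in(0,1)$ such that $\|\sigma(m)\|\le\theta$ for every continuous unitary representation $\sigma$ without non-zero invariant vectors \cite[\S6.2]{BHV}. Put $\eta=(1-\theta)/4$ and $\theta_1=1-\eta$. For an $H$-system $\sS$, define
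\[
P=\frac12\int\big(U(h)+U(h)^*\big)\,dm(h),\qquad
\E(f)=\langle(1-P)f,f\rangle=\frac12\int\|U(h)f-f\|^2dm(h).
\]
\emph{We write $M(\sS)$ for the spectral subspace of $P$ corresponding to $[\theta_1,1]$.}

We define $\E$ by the same formula in any continuous unitary representation of $H$. There, if $\xi_0$ is the projection of $\xi$ onto the invariant vectors,
\begin{equation}\label{eq:gap}
4\eta\,\|\xi-\xi_0\|^2\le\E(\xi).
\end{equation}
We also need the Araki--Yamagami inequality \cite{AY} for Hilbert--Schmidt operators, where $|F|=(F^*F)^{1/2}$:
\begin{equation}\label{eq:AY}
\big\||F|-|F'|\big\|_2^2\le2\|F-F'\|_2^2 .
\end{equation}

\begin{lem}\label{lem:basic}
We have $\dim M(\sS)\le4\dim V$. For every unit vector $f\in M(\sS)$, every Borel set $B$ and every $k\geq1$,
\begin{equation}\label{eq:UI}
\|1_Bf\|\le\theta_1^{-k}\nu(B)^{1/2}+(\theta/\theta_1)^k .
\end{equation}
In particular, any sequence of unit vectors $f_j\in M(\sS_j)$ is equi-integrable.
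\end{lem}

\begin{proof}
Write $f=P^kf'$ with $\|f'\|\le\theta_1^{-k}$. If $P_0$ denotes averaging by $m$ on scalar functions, then $|f|\le P_0^k|f'|$ pointwise. By ergodicity, $P_0^k|f'|$ is within $\theta^k\|f'\|$ in $L^2$ of the constant $\int|f'|\,d\nu\le\|f'\|$. This proves \eqref{eq:UI}.

Now let $f_1,\dots,f_n\in M(\sS)$ be orthonormal. Let $F(x):\C^n\to V$ have columns $f_i(x)$, and put $A(x)=|F(x)|$ and $A_0=\int A\,d\nu$. Since $|\alpha(h,x)F(x)|=A(x)$, inequality \eqref{eq:AY} gives $\E(A)\le2\eta n$ in the translation representation on $L^2(\Omega;\Mat_n(\C))$. We have $\int A^2d\nu=1$, so by \eqref{eq:gap} the positive matrix $1-A_0^2=\int(A-A_0)^2d\nu$ has trace at most $n/2$. As $0\le A_0\le1$ and $A(x)$ has rank at most $\dim V$,
\[
n/2\le\Tr A_0^2\le\Tr A_0\le\sqrt{\dim V}\int\|A(x)\|_2\,d\nu(x)\le\sqrt{n\dim V}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:gap}
Let $(\sS_j)$ be asymptotically flat. A bounded sequence $f_j\in L^2(\sS_j)$ is asymptotically invariant if and only if $\dist(f_j,M(\sS_j))\to0$. In this case it is equi-integrable.
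\end{lem}

\begin{proof}
One direction follows from $\eta\,\dist(f,M(\sS))^2\le\E(f)$, and the last assertion follows from Lemma~\ref{lem:basic}. For the converse we prove the following claim.

\emph{If $f_j\in M(\sS_j)$ are unit vectors and $\|P_jf_j-\beta f_j\|\to0$ for some $\beta\in[\theta_1,1]$, then $\beta=1$ and a subsequence of $(f_j)$ is asymptotically invariant.}

The errors $o(1)$ below are uniform on compact sets. By Lemma~\ref{lem:basic} we may use \eqref{eq:mult}. It gives $U_j(e)f_j=f_j+o(1)$, then $U_j(h)^*f_j=U_j(h^{-1})f_j+o(1)$, and then
\begin{equation}\label{eq:eigen}
\beta\,U_j(g)f_j=\int U_j(gh)f_j\,dm(h)+o(1).
\end{equation}
So the functions $\varphi_j(g)=\langle U_j(g)f_j,f_j\rangle$ satisfy
\[
|\varphi_j(g)-\varphi_j(g')|\le\beta^{-1}\|gm-g'm\|+o(1),
\]
where $g\mapsto gm$ is continuous in total variation norm. By the Arzel\`a--Ascoli diagonal argument, a subsequence converges uniformly on compact sets to a continuous function $\varphi$. This function is positive definite, since $\varphi(h^{-1}g)=\lim\langle U_j(g)f_j,U_j(h)f_j\rangle$ by \eqref{eq:mult}. Let $\sigma$ be its GNS representation, with cyclic unit vector $\xi$. By \eqref{eq:eigen}, $\sigma(m)\xi=\beta\xi$. As $\beta>\theta$, the vector $\xi$ is invariant. Hence $\beta=1$ and $\varphi=1$, which proves the claim.

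Applying the claim to eigenvectors along subsequences shows that the eigenvalues of $P_j$ on $M(\sS_j)$ tend to $1$ uniformly. So every subsequence of a sequence of unit vectors $f_j\in M(\sS_j)$ satisfies the hypothesis of the claim with $\beta=1$. Therefore $(f_j)$ is asymptotically invariant.
\end{proof}

\begin{cor}\label{cor:compare}
Let $(\sS_j)$ and $(\sS'_j)$ be asymptotically flat. Let $J_j:L^2(\sS_j)\to L^2(\sS_j')$ be isometries that take asymptotically invariant sequences to asymptotically invariant sequences. Then $\dist(J_jf,M(\sS_j'))\to0$ uniformly over unit vectors $f\in M(\sS_j)$. In particular $\dim M(\sS_j)\le\dim M(\sS'_j)$ for large $j$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:gap} to unit vectors $f_j$ that maximize the distance, and then to $J_jf_j$.
\end{proof}

The next lemma is a version over a measure space of an argument of Bekka and Valette \cite{BV}. A cocycle $\kappa:H\times\Omega\to\U(\C^k)$ is \emph{irreducible} if the only elements of $L^\infty(\Omega;\Mat_k(\C))$ that commute with the associated representation on $L^2(\Omega;\C^k)$ are the constant scalars.

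\begin{lem}\label{lem:finiterank}
Let $H$ be discrete, let $(\Omega,\nu,\alpha)$ be an $H$-system, and let $\kappa_0:H\times\Omega\to\U(\KK)$ be a cocycle, with $\KK$ separable. Suppose that a unit vector $F\in L^2(\Omega;V\otimes\KK)$ has $\E(F)\le\eta/2$ with respect to $\alpha\otimes\kappa_0$. Then there are an irreducible cocycle $\kappa:H\times\Omega\to\U(\C^k)$ and a unit vector $f\in L^2(\Omega;V\otimes\C^k)$ with $\E(f)\le2\E(F)$ with respect to $\alpha\otimes\kappa$.
\end{lem}

\begin{proof}
View $F(x)$ as an operator $\overline V\to\KK$ and put $A(x)=|F(x)^*|$. Conjugation by $\kappa_0$ defines a unitary representation of $H$ on the square integrable fields of Hilbert--Schmidt operators on $\KK$. In this representation $\E(A)\le2\E(F)\le\eta$, by \eqref{eq:AY}. By \eqref{eq:gap}, the projection $A_0$ of $A$ onto the invariant vectors satisfies $\|A-A_0\|\le1/2$. It is a field of positive operators, since it lies in the closed convex hull of the orbit of $A$.

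For $t>0$, the projections $q_t(x)=1_{(t,\infty)}(A_0(x))$ form an invariant field of finite rank, and
\[
\|(1-q_t)F\|=\|(1-q_t)A\|\le\tfrac12+\|(1-q_t)A_0\|.
\]
The last term tends to $0$ with $t$, so we can fix $t$ with $\|q_tF\|^2\geq1/2$. Invariant fields of projections have constant rank by ergodicity. Hence $q_t$ is a finite sum of minimal ones $p_i$. These commute with the operators $U(h)$, so $\sum_i\E(p_iF)\le\E(F)$, while $\sum_i\|p_iF\|^2\ge1/2$. Thus some non-zero $p_iF$ satisfies $\E(p_iF)\le2\E(F)\|p_iF\|^2$. A measurable choice of orthonormal bases of the ranges of the $p_i(x)$ gives $\kappa$ and $f$.
\end{proof}

\subsection{Translating the measure}\label{sec:move}

Let $X=G/\Gamma$, with invariant probability measure $\mu$. The orbit $Y=L\Gamma/\Gamma\cong L/L(\Z)$ is closed and $\mu$-null, and carries an $L$-invariant probability measure $\nu_Y$. Fix a Borel section $s:X\to G$ that takes compact sets to relatively compact sets, is continuous at $\mu$-almost every point, and satisfies $s(Y)\subset L$. To get one, patch local sections along a locally finite partition with null boundaries, and then redefine the result on $Y$ in the same way. Put
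\[
c(g,x)=s(gx)^{-1}g\,s(x)\in\Gamma .
\]
Then $c(gh,x)=c(g,hx)c(h,x)$, and $c$ takes finitely many values on each compact subset of $G\times X$. We also write $c$ for the product cocycle $G^2\times X^2\to\Gamma^2$.

\begin{prop}\label{prop:move}
Let $k\in\{1,2\}$, let $(\Pi_j)$ be an asymptotic representation of $\Gamma^k$, and let $H\le G^k$ be a closed subgroup with property (T). For an ergodic $H$-invariant probability measure $\nu$ on $X^k$, let $\sS_j(\nu)$ be the $H$-system $(X^k,\nu,\Pi_j\circ c)$. Let $\mathcal N$ be a tight set of such measures, and let $B$ be a compact subset of the normalizer of $H$.

Then $(\sS_j(\nu_j))$ is asymptotically flat for any choice of $\nu_j\in\mathcal N$. Moreover, for all large $j$,
\[
\dim M(\sS_j(b\nu))=\dim M(\sS_j(\nu))\qquad\text{for all }\nu\in\mathcal N,\ b\in B.
\]
\end{prop}

\begin{proof}
The defect
\[
D_j(g,h,x)=\|\Pi_j(c(gh,x))-\Pi_j(c(g,hx))\Pi_j(c(h,x))\|
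\]
is at most $2$, and tends to zero uniformly on compact subsets of $G^k\times G^k\times X^k$. With tightness this gives the first assertion. The same applies to the tight set $B\mathcal N$.

For the second assertion it suffices to treat arbitrary sequences $\nu_j\in\mathcal N$ and $b_j\in B$. Define isometries $J_j:L^2(\sS_j(\nu_j))\to L^2(\sS_j(b_j\nu_j))$ by $(J_jf)(b_jx)=\Pi_j(c(b_j,x))f(x)$. For $h\in H$ put $h_j=b_j^{-1}hb_j\in H$. Since $hb_j=b_jh_j$,
\[
\|U_j(h)J_jf-J_jU_j(h_j)f\|^2\le\int\big(D_j(h,b_j,x)+D_j(b_j,h_j,x)\big)^2|f(x)|^2d\nu_j(x).
\]
An asymptotically invariant sequence $(f_j)$ is equi-integrable, so for $f=f_j$ the right side tends to zero uniformly for $h$ in a compact set. The $h_j$ then also stay in a compact set. Hence $(J_jf_j)$ is asymptotically invariant, and Corollary~\ref{cor:compare} gives one inequality. The same argument for $b_j\nu_j$ and $b_j^{-1}$ gives the other.
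\end{proof}

Over a closed orbit, almost invariant sections give almost invariant vectors.

\begin{lem}\label{lem:vectors}
Let $(H,Z,\nu)$ be $(G,X,\mu)$ or $(L,Y,\nu_Y)$. Let $\sigma_j:\Gamma\to\U(\KK_j)$ be maps with $\sigma_j(e)=1$, where the $\KK_j$ are separable Hilbert spaces. Suppose that there are equi-integrable unit vectors $f_j\in L^2(Z,\nu;\KK_j)$ that are asymptotically $H$-invariant with respect to $\sigma_j\circ c$. Then for every finite set $S\subset H\cap\Gamma$ there are unit vectors $v_j\in\KK_j$ with $\max_{\gamma\in S}\|\sigma_j(\gamma)v_j-v_j\|\to0$.
\end{lem}

\begin{proof}
Choose a compact $Q\subset Z$ with $\|1_Qf_j\|^2\geq1/2$ for all $j$. For $\gamma\in H\cap\Gamma$ and $x,y\in Q$, the element $g=s(y)\gamma s(x)^{-1}$ lies in a compact set $C_\gamma\subset H$, and satisfies $gx=y$ and $c(g,x)=\gamma$. The group $H$ is unimodular. So for fixed $x$, the map $y\mapsto g$ carries $\nu|_Q$ to the restriction of Haar measure, suitably normalized, to a subset of $C_\gamma$. Therefore
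\[
\int_Q\int_Q|f_j(y)-\sigma_j(\gamma)f_j(x)|^2\,d\nu(y)\,d\nu(x)\le\int_{C_\gamma}\|f_j-U_j(g)f_j\|^2\,dg\to0 .
\]
Comparing with the case $\gamma=e$, we get $\sum_{\gamma\in S}\int_Q|\sigma_j(\gamma)f_j(x)-f_j(x)|^2d\nu(x)\to0$. Take $v_j=f_j(x_j)/|f_j(x_j)|$ for suitable $x_j\in Q$.
\end{proof}

\subsection{Finding a true representation: step 1}

Let $\Lambda=\SL_6(\Z)$ be the upper left block of $\Gamma$, acting diagonally on $X^2$. It commutes with
\[
a=\mathrm{diag}(2,2,2,2,2,2,2^{-6}).
\]
For an integer $r\geq0$, let $\nu_r$ be the image of $\mu$ under $x\mapsto(a^rx,x)$. These measures are $\Lambda$-invariant and ergodic. They form a tight set, because both marginals are $\mu$. By mixing, $\nu_r\to\mu^2=\mu\otimes\mu$ weakly.

Let $\Pi_j(\gamma,\gamma')=\pi_j(\gamma)\otimes\overline{\pi_j(\gamma')}$, acting on $V_j=\C^{d_j}\otimes\overline{\C^{d_j}}$. This is an asymptotic representation of $\Gamma^2$. Over $\nu_0$, the constant section given by the identity matrix is invariant, so $M(\sS_j(\nu_0))\neq0$. Apply Proposition~\ref{prop:move} with $B=\{(a,e)\}$. For large $j$, we get $M(\sS_j(\nu_r))\ne0$ for \emph{all} $r$. Choose unit vectors $f_{j,r}$ in these spaces. Lemma~\ref{lem:gap}, applied along arbitrary sequences $r_j$, shows that
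\[
\epsilon_j=\sup_r\E(f_{j,r})\to0 .
\]

We now fix a large $j$ and let $r\to\infty$. Let $\Lambda$ act on the Polish space $\Omega=X^2\times V_j^\Lambda$ by $\lambda(p,w)=(\lambda p,w(\,\cdot\,\lambda))$. The map $p\mapsto(p,(f_{j,r}(\lambda p))_{\lambda\in\Lambda})$ is equivariant, so it carries $\nu_r$ to an invariant measure $\tilde\nu_r$ on $\Omega$. Each coordinate $w(\lambda)$ has second moment $1$ and $V_j$ is finite dimensional, so the $\tilde\nu_r$ are tight. Let $\tilde\nu$ be a weak limit of a subsequence. It is invariant and projects to $\mu^2$.

Put $F(p,w)=w(e)$. By \eqref{eq:UI}, $|F|^2$ is uniformly integrable with respect to the $\tilde\nu_r$, so $\int|F|^2d\tilde\nu=1$. For each $\lambda\in\Lambda$, the function
\[
(p,w)\mapsto|F(\lambda(p,w))-\Pi_j(c(\lambda,p))F(p,w)|^2
\]
is non-negative and continuous $\tilde\nu$-almost everywhere. Its $\tilde\nu$-integral is therefore at most the lower limit of its $\tilde\nu_r$-integrals along the subsequence. Hence $\E(F)\le\epsilon_j$ in $L^2(\tilde\nu;V_j)$.

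Disintegrate $\tilde\nu=\int\tilde\nu^p\,d\mu^2(p)$. By ergodicity of $\mu^2$, the dimension of $L^2(\tilde\nu^p)$ is almost everywhere constant. So $L^2(\tilde\nu)\cong L^2(X^2,\mu^2;\KK)$ for a separable $\KK$, with $\Lambda$ acting through a cocycle $\kappa_0$. Lemma~\ref{lem:finiterank} now gives the outcome of this step:

\emph{For large $j$ there is an irreducible cocycle $\kappa_j:\Lambda\times X^2\to\U(\C^{k_j})$ over $\mu^2$ such that}
\begin{equation}\label{eq:step1}
M\big(X^2,\mu^2,(\Pi_j\circ c)\otimes\kappa_j\big)\neq0 .
\end{equation}

\subsection{Finding a true representation: step 2}

There are no approximations in this step. Let $\kappa:\Lambda\times X^2\to\U(\C^k)$ be an irreducible cocycle over $\mu^2$, and let $K$ be the associated representation of $\Lambda$ on $\LL=L^2(X^2;\C^k)$. For $g\in G$ put $(\tau(g)f)(x,y)=f(g^{-1}x,y)$. We say that a unitary on $\LL$ \emph{covers} $g$ if it equals $w\tau(g)$ for some $w\in L^\infty(X^2;\U(\C^k))$. A tilde denotes the universal cover of a Lie group. A \emph{lift} of a connected Lie subgroup $Z\le G$ is a continuous unitary representation of $\widetilde Z$ on $\LL$ in which each element covers its image in $Z$.

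We use Bargmann's theorem \cite{Bar}: a continuous projective unitary representation of a connected semisimple Lie group comes from a continuous unitary representation of its universal cover. The next proof rests on the local rigidity of cocycles of groups with property (T), an idea from Popa's deformation/rigidity theory; see \cite{Popa,PV,Ioa}.

\begin{lem}\label{lem:lift}
Let $\Lambda_0\le\Lambda$ be an infinite subgroup with property (T). Let $Z\le G$ be a copy of $\SL_n(\R)$, $n\geq2$, that commutes with $\Lambda_0$. Then $Z$ has a unique lift that commutes with $K(\Lambda_0)$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the commutant of $K(\Lambda_0)$ in $L^\infty(X^2;\Mat_k(\C))$. For $w,w'\in\mathcal C$ the function $\Tr(w^*w')$ is constant, by ergodicity. So $\dim\mathcal C\le k^2$.

\emph{Uniqueness.} Every continuous homomorphism from $\widetilde Z$ to a compact Lie group is trivial. A lift that commutes with $K(\Lambda_0)$ acts on $\mathcal C$ by conjugation, and hence commutes with $\mathcal C$. If $W,W'$ are two such lifts, $z\mapsto W'(z)W(z)^*$ is therefore a continuous homomorphism into the unitary group of $\mathcal C$. So it is trivial.

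\emph{Existence.} Decomposing along minimal projections of $\mathcal C$, we may assume $\mathcal C=\C$. For $z\in Z$, the formula
\[
w\mapsto K(\lambda)\,w\,\tau(z)K(\lambda)^*\tau(z)^*\qquad(\lambda\in\Lambda_0)
\]
preserves $L^\infty(X^2;\Mat_k(\C))$, because $z$ commutes with $\Lambda_0$. It extends to a unitary representation of $\Lambda_0$ on $L^2(X^2;\Mat_k(\C))$. For each $\lambda$, the image of the constant function $1$ tends to $1$ as $z\to e$, by continuity of translation in $L^2$. By property (T), the projection $w_z$ of $1$ onto the invariant vectors tends to $1$ in $L^2$ as $z\to e$.

The pointwise norm of $w_z$ is constant by ergodicity, and $w_zw_z^*\in\mathcal C=\C$. So for $z$ near $e$ we may rescale $w_z$ by a positive number to make it unitary. Then $w_z\tau(z)$ covers $z$, commutes with $K(\Lambda_0)$, and tends strongly to $1$ as $z\to e$. As $Z$ is connected, every $z\in Z$ is covered by a unitary that commutes with $K(\Lambda_0)$. This unitary is unique up to a scalar. We obtain a continuous projective representation of $Z$, and Bargmann's theorem gives the lift.
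\end{proof}

\begin{lem}\label{lem:extend}
There is a lift $W$ of $G$ that is scalar on the kernel of $\widetilde G\to G$ and satisfies $K(\lambda)W(g)K(\lambda)^*=W(\lambda g\lambda^{-1})$ for all $\lambda\in\Lambda$ and $g\in\widetilde G$.
\end{lem}

\begin{proof}
For $J\subset\{1,\dots,7\}$ put $J'=\{1,\dots,6\}\setminus J$, and let $\SL_J$ be the special linear group on the coordinates in $J$. Call $J$ \emph{small} if $|J|\geq2$ and $|J'|\geq3$. For small $J$, Lemma~\ref{lem:lift} gives a lift $W_J$ of $\SL_J(\R)$ that commutes with $K(\SL_{J'}(\Z))$. If $I\subset J$ are small, then $W_I$ also commutes with $K(\SL_{J'}(\Z))$. By uniqueness, it is the composition of $W_J$ with $\widetilde{\SL}_I(\R)\to\widetilde{\SL}_J(\R)$.

Let $\tilde e_{il}(t)$ be the one-parameter subgroup of a universal cover that lies over $e_{il}(t)$, and put $x_{il}(t)=W_{\{i,l\}}(\tilde e_{il}(t))$. We claim that these satisfy the Steinberg relations:
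\begin{align*}
x_{il}(s)x_{il}(t)&=x_{il}(s+t),\\
[x_{il}(s),x_{ll'}(t)]&=x_{il'}(st)&&(i\ne l'),\\
[x_{il}(s),x_{i'l'}(t)]&=1&&(i\neq l',\ l\neq i').
\end{align*}
By continuity in $s$ and $t$, these relations hold among the $\tilde e_{il}$ in each $\widetilde{\SL}_J(\R)$. So they hold for the $x_{il}$ whenever the indices involved form a small set. The only other case is the last relation with four distinct indices in $\{1,\dots,6\}$. In that case $x_{i'l'}(t)=[x_{i'7}(t),x_{7l'}(1)]$, and $x_{il}(s)$ commutes with both entries, because $\{i,l,i',7\}$ and $\{i,l,l',7\}$ are small. This proves the claim.

Let $\mathcal G$ be the group generated by the $x_{il}(t)$. It is already generated by the $x_{n7}(t)$ and $x_{7n}(t)$ with $n\le6$. Let $\lambda=e_{il}(1)$ with $i,l\le6$, and let $J=\{i,l,n,7\}$ with $n\le6$. Then $g\mapsto K(\lambda)W_J(\lambda^{-1}g\lambda)K(\lambda)^*$ is a lift of $\SL_J(\R)$ that commutes with $K(\SL_{J'}(\Z))$, so it equals $W_J$. Letting $n$ vary, we find that
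\begin{equation}\label{eq:inner}
K(e_{il}(1))\text{ and }x_{il}(1)\text{ induce the same conjugation on }\mathcal G .
\end{equation}

The group presented by the Steinberg relations is a central extension of $G$ \cite[\S\S6--7]{St}. The image in $\mathcal G$ of an element of the kernel covers $e$ and is central in $\mathcal G$. By \eqref{eq:inner} it commutes with $K(\Lambda)$, so by irreducibility it is a scalar. Thus $e_{il}(t)\mapsto x_{il}(t)$ defines a projective representation of $G$.

By Gaussian elimination and \eqref{eq:elem}, an element of $G$ close to $e$ is a product of a bounded number of elementary matrices close to $e$. So the projective representation is continuous, and Bargmann's theorem gives $W$. The conjugation formula follows from \eqref{eq:inner}.
\end{proof}

\subsection{Finding a true representation: step 3}

Apply Lemma~\ref{lem:extend} to $\kappa_j$, obtaining $W_j$ and $K_j$ on $\LL_j$. The group $\widetilde G\rtimes\Lambda$ acts on $X^2$ by $(g,\lambda)(x,y)=(g\lambda x,\lambda y)$. Its continuous representation $(g,\lambda)\mapsto W_j(g)K_j(\lambda)$ is given by a Borel cocycle $\hat\kappa_j$ over this action, which extends $\kappa_j$. Therefore
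\begin{equation}\label{eq:big}
\alpha_j\big((g,\lambda),(x,y)\big)=\pi_j(c(g\lambda,x))\otimes\overline{\pi_j(c(\lambda,y))}\otimes\hat\kappa_j\big((g,\lambda),(x,y)\big)
\end{equation}
defines an asymptotically flat sequence of $(\widetilde G\rtimes\Lambda)$-systems over $\mu^2$. By \eqref{eq:step1} and Lemma~\ref{lem:gap}, there are equi-integrable unit vectors $f_j\in V_j\otimes\LL_j$ that are asymptotically $\Lambda$-invariant.

\begin{lem}\label{lem:mautner}
The sequence $(f_j)$ is asymptotically $\widetilde G$-invariant.
\end{lem}

\begin{proof}
Let $N^+\cong\R^6$ be the group generated by the $e_{i7}(t)$, and let $N^-$ be its transpose. We also view them as subgroups of $\widetilde G$. Let $N$ be one of the two, and let $H=N\rtimes\Lambda$, which has property (T). For $r\in\{0,1,\dots,\infty\}$, let $\sS_j^r$ be the $H$-system obtained by pulling back the action and the map \eqref{eq:big} along the endomorphism $(v,\lambda)\mapsto(2^{-r}v,\lambda)$ of $H$. Here $2^{-\infty}=0$. These actions are ergodic because that of $\Lambda$ is. The sequence $(\sS_j^{r_j})$ is asymptotically flat for any choice of $r_j$. Write $M_j^r=M(\sS_j^r)$. For fixed $j$, these are subspaces of the same Hilbert space.

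For finite $r_j$, the systems $\sS_j^{r_j}$ and $\sS_j^{r_j+1}$ differ by a fixed automorphism of $H$. So they have the same asymptotically invariant sequences. By Corollary~\ref{cor:compare}, for all large $j$,
\[
\dim M_j^r=\dim M_j^0\qquad\text{for all }r<\infty .
\]

By Lemma~\ref{lem:gap}, for large $j$ the form $\E$ of $\sS_j^\infty$ is at most $\eta/2$ on the unit sphere of $M_j^\infty$. Fix such a $j$. As $v\to0$ in $N$, we have $W_j(v)\to1$ strongly, and $c(v\lambda,x)\to c(\lambda,x)$ for almost every $x$. So as $r\to\infty$, the form $\E$ of $\sS_j^r$ converges pointwise to that of $\sS_j^\infty$. The convergence is uniform on the unit sphere of $M_j^\infty$, which is finite dimensional by Lemma~\ref{lem:basic}. For large $r$, the orthogonal projection onto $M_j^r$ is therefore injective on $M_j^\infty$. It follows that $\dim M_j^\infty\le\dim M_j^0$.

On the other hand, asymptotic invariance for $\sS_j^0$ implies asymptotic invariance for $\sS_j^\infty$. By Corollary~\ref{cor:compare}, the orthogonal projection $M_j^0\to M_j^\infty$ moves unit vectors by $o(1)$. It is thus injective for large $j$, and by the dimension inequality it is bijective. Hence every unit vector of $M_j^\infty$ is within $o(1)$ of $M_j^0$. By Lemma~\ref{lem:gap}, $(f_j)$ is asymptotically $N$-invariant.

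As noted in the proof of Lemma~\ref{lem:extend}, elements near $e$ are bounded products of elementary matrices near $e$. Each of those lies in $N^\pm$ or is a commutator of small elements of $N^+$ and $N^-$. Since $\widetilde G$ is connected, each of its compact subsets lies in a finite product of compact subsets of $N^\pm$. The lemma now follows from \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:true}]
The kernel of $\widetilde G\to G$ has order two. Its generator $\zeta$ acts in the system \eqref{eq:big} by the scalar $W_j(\zeta)=\pm1$. By Lemma~\ref{lem:mautner}, this scalar is $1$ for large $j$. So $W_j$ is a representation of $G$.

Together with multiplication by functions of the first variable, $W_j$ forms a system of imprimitivity based on $G/\Gamma$. By Mackey's imprimitivity theorem \cite{Mac}, it is induced. That is, there are a unitary representation $\rho'_j$ of $\Gamma$ on a separable Hilbert space $\KK_j$, and an $L^\infty(X)$-linear unitary identification $\LL_j\cong L^2(X;\KK_j)$, under which $W_j$ is given by the cocycle $\rho_j'\circ c$. The operators $U_j(g)$, $g\in G$, on $L^2(X;V_j\otimes\KK_j)$ are then given by $\sigma_j\circ c$, where
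\[
\sigma_j(\gamma)=\pi_j(\gamma)\otimes1\otimes\rho'_j(\gamma).
\]
By Lemmas~\ref{lem:mautner} and~\ref{lem:vectors}, $\sigma_j$ has unit vectors that are asymptotically invariant under a finite generating set of $\Gamma$, and hence under every element.

Now apply Lemma~\ref{lem:finiterank} with $H=\Gamma$, with $\Omega$ a point, $\alpha=\pi_j$ and $\kappa_0=1\otimes\rho_j'$. It gives irreducible finite dimensional representations, which we write as $\overline{\rho_j}$, and asymptotically invariant unit vectors for $\pi_j\otimes\overline{\rho_j}$. Viewed as Hilbert--Schmidt operators, these vectors are the $T_j$. The finitely many indices $j$ that we discarded are irrelevant.
\end{proof}

\subsection{Returning to the closed orbit: step 4}

In this step $H=L$, and $\sS_j(\nu)=(X,\nu,\pi_j\circ c)$. For $u\in\R^3$ put
\[
n(u)=e_{47}(u_1)\,e_{57}(u_2)\,e_{67}(u_3).
\]
This element commutes with $L$, and $a$ normalizes $L$. So the measures $a^rn(u)\nu_Y$ are $L$-invariant and ergodic.

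For real vectors, let $|\cdot|$ be the sup norm and $\|\cdot\|_{\Z}$ the distance to the nearest integer vector. Since $\sum_{k\in\Z^3\setminus\{0\}}|k|^{-4}<\infty$, we can fix $c_0>0$ such that the compact set
\[
\mathcal D=\big\{u\in[0,1]^3:\ \|k\cdot u\|_{\Z}\geq c_0|k|^{-4}\text{ for all }k\in\Z^3\setminus\{0\}\big\}
\]
has positive Lebesgue measure. Let $\ell(g,w)\in L$ be the element with blocks $g$ and $v=gw$. Then $\nu_Y$ is the law of $\ell(g,w)\Gamma$, where $g$ is uniform in a fundamental domain for $\SL_3(\R)/\SL_3(\Z)$ and $w$ is independent and uniform in $[0,1]^3$.

\begin{lem}\label{lem:tight}
The set of measures $\{a^rn(u)\nu_Y:\ r\geq0,\ u\in\mathcal D\}$ is tight.
\end{lem}

\begin{proof}
Put $t=2^r$. Implied constants depend only on $c_0$. We first show that for $u\in\mathcal D$,
\begin{equation}\label{eq:count}
\#\{1\le q\le t^6:\ \|qu\|_{\Z}\le1/t\}=O(t^3).
\end{equation}
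Let $D=\lceil t/6\rceil$, and consider the trigonometric polynomial
\[
\Phi(x)=\prod_{l=1}^3\Big|\frac1D\sum_{k=0}^{D-1}e^{2\pi ikx_l}\Big|^2 .
\]
If $\|x\|_{\Z}\le1/t$, each exponential has real part at least $1/2$, so $\Phi(x)\geq2^{-6}$. The Fourier coefficients of $\Phi$ lie in $[0,D^{-3}]$ and vanish for $|k|>t$. Summing geometric series in $q$, we bound the left side of \eqref{eq:count} by
\[
2^6D^{-3}\Big(t^6+\sum_{0<|k|\le t}\|k\cdot u\|_{\Z}^{-1}\Big).
\]
The $O(t^3)$ points $k\cdot u$ with $|k|\le t$ include $0$ and are $c_0(2t)^{-4}$-separated in $\R/\Z$. So the last sum is $O(t^4\log(2t))$, and \eqref{eq:count} follows.

The lattice $a^rn(u)\ell(g,w)\Z^7$ consists of the vectors
\[
\big(t\,g(k+qw),\ t(k'+qu),\ t^{-6}q\big),\qquad k,k'\in\Z^3,\ q\in\Z .
\]
Suppose that a non-zero one has norm less than $\delta<1$. We may assume $q\geq0$. If $q=0$, then $k'=0$, and $g\Z^3$ has a non-zero vector of norm less than $\delta$. The probability of this event does not depend on $r$ or $u$, and tends to $0$ with $\delta$.

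If $q>0$, then $q$ is counted in \eqref{eq:count}. For fixed $g$ and $q$, the point $qw$ is uniform modulo $\Z^3$. So the probability that $|g(k+qw)|<\delta/t$ for some $k$ is at most $(2\delta/t)^3$. By \eqref{eq:count}, this case has total probability $O(\delta^3)$. The lemma follows from Mahler's compactness criterion.
\end{proof}

Apply Proposition~\ref{prop:move} to these measures together with $\nu_Y$, taking $B=\{a\}\cup n(\mathcal D)$. By induction on $r$, for all large $j$,
\begin{equation}\label{eq:constant}
\dim M\big(\sS_j(a^rn(u)\nu_Y)\big)=\dim M\big(\sS_j(\nu_Y)\big)\qquad\text{for all }r\geq0,\ u\in\mathcal D .
\end{equation}

We will use the equidistribution of expanding horospheres \cite[Prop.~2.2.1]{KM}, in the following form. The group $N^+$ is the expanding horospherical subgroup of $a$. Let $\Gamma_1\le G$ be a lattice, let $x\in G/\Gamma_1$, and let $v$ be a random element of $N^+$ with a bounded, compactly supported density. Then, as $r\to\infty$, the law of $a^rvx$ converges weakly to the invariant probability measure on $G/\Gamma_1$.

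\begin{proof}[Proof of Proposition \ref{prop:descent}]
Put $\Delta_j(\gamma)=\pi_j(\gamma)T_j-T_j\rho_j(\gamma)$. By dominated convergence,
\[
\delta_j=\frac12\int_L\int_X\|\Delta_j(c(h,x))\|_2^2\,d\mu(x)\,dm(h)\to0 .
\]
Fix $j$ so large that $\delta_j<\eta$ and \eqref{eq:constant} holds. The kernel $\Gamma_1$ of $\rho_j$ has finite index in $\Gamma$. Let $\xi\in\HH_j$ be an $L(\Z)$-invariant unit vector, and for $g\in G$ put
\[
\Xi(g)=\rho_j\big(s(g\Gamma)^{-1}g\big)\xi .
\]
This function is right invariant under $\Gamma_1$ and under $L(\Z)$. It satisfies $\Xi(hg)=\rho_j(c(h,g\Gamma))\Xi(g)$. For $h\in L$, consider the functions on $G/\Gamma_1$
\[
\Psi(g)=|T_j\Xi(g)|^2,\qquad\Psi_h(g)=|\Delta_j(c(h,g\Gamma))\Xi(g)|^2,
\]
where the norms are those of $\C^{d_j}$. They are bounded and almost everywhere continuous. By Schur's lemma, for any operator $A$ defined on $\HH_j$, the average of $|A\rho_j(\gamma)\xi|^2$ over $\gamma\in\Gamma/\Gamma_1$ is $\|A\|_2^2/\dim\rho_j$. Averaging over the fibers of $G/\Gamma_1\to X$ therefore gives
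\begin{equation}\label{eq:schur}
\int_{G/\Gamma_1}\Psi=\frac1{\dim\rho_j},\qquad
\frac12\int_L\Big(\int_{G/\Gamma_1}\Psi_h\Big)dm(h)=\frac{\delta_j}{\dim\rho_j}.
\end{equation}

Since $\Xi$ is right $L(\Z)$-invariant, we can define $f_{r,u}\in L^2(\sS_j(a^rn(u)\nu_Y))$ by
\[
f_{r,u}\big(a^rn(u)\ell\,\Gamma\big)=T_j\,\Xi\big(a^rn(u)\ell\big),\qquad\ell\in L .
\]
With $\ell=\ell(g,w)$ random as above, we have
\[
\|f_{r,u}\|^2=\mathbb E\,\Psi(a^rn(u)\ell),\qquad
\E(f_{r,u})=\frac12\int_L\mathbb E\,\Psi_h(a^rn(u)\ell)\,dm(h).
\]
Now let $u$ be independent and uniform in $\mathcal D$. We have $n(u)\ell(g,w)=v\,\ell(g,0)$, where $v\in N^+\cong\R^6$ has coordinates $(gw,u)$. For fixed $g$, the element $v$ has a bounded, compactly supported density. So $a^rn(u)\ell\,\Gamma_1$ equidistributes in $G/\Gamma_1$ as $r\to\infty$. By dominated convergence in $h$, the averages over $u$ of $\|f_{r,u}\|^2$ and $\E(f_{r,u})$ converge to the two quantities in \eqref{eq:schur}.

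As $\delta_j<\eta$, there are $r\ge0$ and $u\in\mathcal D$ with $\E(f_{r,u})<\eta\|f_{r,u}\|^2$. Hence $M(\sS_j(a^rn(u)\nu_Y))\neq0$. The integer $r$ depends on $\rho_j$ and may be huge, but \eqref{eq:constant} holds for all $r$. We conclude that $M(\sS_j(\nu_Y))\neq0$ for all large $j$.

By Lemma~\ref{lem:gap}, unit vectors in these spaces are equi-integrable and asymptotically $L$-invariant. Lemma~\ref{lem:vectors} gives unit vectors $v_j\in\C^{d_j}$ that are asymptotically invariant under a finite generating set of $L(\Z)$, and hence under every element of $L(\Z)$.
\end{proof}

\subsection{Finite quotients: step 5}

We prove Proposition~\ref{prop:finite}. The reduction to prime powers and the final averaging are taken from \cite{MS}. The additional ingredient is the choice of a character of maximal size.

An irreducible finite dimensional unitary representation of $\Gamma$ factors through some $\SL_7(\Z/N\Z)$. It is then a tensor product of representations of groups $\SL_7(\Z/p^r\Z)$, and a tensor product of invariant vectors is invariant. So let $R=\Z/p^r\Z$, and let $\phi$ be a non-zero finite dimensional unitary representation of $\SL_7(R)$. We must find a non-zero $L(R)$-invariant vector.

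For disjoint $I,J\subset\{1,\dots,7\}$, let $A_{I,J}\cong R^{I\times J}$ be the abelian group generated by the $e_{il}(t)$ with $i\in I$, $l\in J$. Its characters are
\[
(t_{il})\mapsto\exp\Big(\frac{2\pi\sqrt{-1}}{p^r}\sum_{i,l}\xi_{il}t_{il}\Big),\qquad\xi\in R^{I\times J}.
\]
The \emph{size} of $\xi$ is the cardinality of its row span. Equivalently, it is the index in $R^I$ of the left kernel of $\xi$. Conjugation by $\SL_I(R)\times\SL_J(R)$ permutes the characters that occur in $\phi$. It acts by row and column operations, so it preserves size. Appending a row to $\xi$ does not decrease its size, and deleting a zero column does not change it.

Among the characters of $A_{\{1,2,3,4\},\{5,6,7\}}$ that occur in $\phi$, choose one, $\xi$, of maximal size $D$. Put $A'=A_{\{1,2,3\},\{4,5,6,7\}}$ and $A''=A_{\{1,2,3\},\{5,6,7\}}$. Then
\begin{equation}\label{eq:max}
\text{every character of $A'$ that occurs in $\phi$ has size at most $D$.}
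\end{equation}
Indeed, by column operations we may assume that the column indexed by $4$ vanishes. The restriction to $A''$ then has the same size, and it extends to a character of $A_{\{1,2,3,4\},\{5,6,7\}}$ that occurs in $\phi$.

By the Smith normal form, we may assume that $\xi$ vanishes outside the entries $\xi_{15},\xi_{26},\xi_{37}$, and that the annihilators of these entries satisfy $\mathfrak a_1\subset\mathfrak a_2\subset\mathfrak a_3$. Thus $\mathfrak a_1\oplus\mathfrak a_2\oplus\mathfrak a_3$ has index $D$ in $R^3$. Let $V_\xi\ne0$ be the $\xi$-isotypic subspace. The stabilizer of $\xi$ in the upper left $\SL_4(R)$ is
\[
S=\{g\in\SL_4(R):\ \text{row $i$ of $g-I_4$ has entries in }\mathfrak a_i\text{ for }i=1,2,3\}.
\]
It acts on $V_\xi$. Let $S_0$ be the kernel of this action, a normal subgroup of $S$. We find three kinds of elements in $S_0$.

\emph{(a) $e_{i4}(t)\in S_0$ for $i\le3$ and $t\in\mathfrak a_i$.} These elements generate an abelian subgroup of $S\cap A'$. Suppose that it has an eigenvector in $V_\xi$ with a non-trivial character. This vector is also an eigenvector of $A''$, so some character $\xi'$ of $A'$ that occurs in $\phi$ extends both characters. The left kernel of $\xi'$ is then a proper subgroup of $\mathfrak a_1\oplus\mathfrak a_2\oplus\mathfrak a_3$. This contradicts \eqref{eq:max}.

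\emph{(b) $e_{il}(t)\in S_0$ for distinct $i,l\le3$ and $t\in\mathfrak a_i$.} This holds because $e_{il}(t)=[e_{i4}(t),e_{4l}(1)]$ and $e_{4l}(1)\in S$.

\emph{(c) $h_{i3}(u)\in S_0$ for $i\le2$ and every unit $u=1+t$ with $t\in\mathfrak a_i$.} We have $t\in\mathfrak a_3$, so by (a),
\[
e_{3i}(-1)e_{i3}(t)e_{3i}(1)=\big[e_{i4}(t)e_{34}(-t),\ e_{43}(1)e_{4i}(1)\big]\in S_0 .
\]
By \eqref{eq:elem}, the left side equals $e_{3i}(-t/u)h_{i3}(u)e_{i3}(t/u)$. Now use (b).

Let $L'\le\SL_4(R)$ be the group of matrices with last row $(0,0,0,1)$. It is conjugate to $L(R)$ in $\SL_7(R)$. We claim that $S\cap L'\subset S_0$. To see this, we reduce $g\in S\cap L'$ to the identity by left multiplication by elements of types (a)--(c), all of which lie in $S_0\cap L'$.

Treat the columns $i=1,2$ in turn. If $\mathfrak a_i\neq R$, then $g_{ii}\in1+\mathfrak a_i$ is a unit. If $\mathfrak a_i=R$, one of $g_{ii},\dots,g_{3i}$ is a unit, and (b) lets us make $g_{ii}$ a unit by adding a lower row to row $i$ if necessary. Use (c) to make $g_{ii}=1$, and (b) to clear the rest of the column. After these two columns, $g_{33}=\det g=1$. Then (b) and (a) clear the last two columns. This proves the claim.

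Finally, take $0\neq v\in V_\xi$. By the claim, the vector
\[
\sum_{g\in L'/(S\cap L')}\phi(g)v
\]
is well defined and $L'$-invariant. Its terms lie in distinct isotypic subspaces, so it is not zero. This proves Proposition~\ref{prop:finite}, and completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Representations of $\SL_6(\Z/2\Z)$}

Embed $\SL_3(R)\ltimes R^3$ in $\SL_6(R)$ as in the definition of $L(R)$, with $I_2$ in place of $I_3$. The analogue of Theorem~\ref{thm:main} then fails, even for a constant sequence of true representations.

\begin{example}\label{ex:six}
An irreducible cuspidal representation of $\SL_6(\Z/2\Z)=\mathrm{GL}_6(\Z/2\Z)$ has no non-zero vector fixed by $\SL_3(\Z/2\Z)\ltimes(\Z/2\Z)^3$.
\end{example}

By Green's formulas \cite{Green}, a cuspidal character vanishes at $g$ unless the characteristic polynomial of $g$ is a power of an irreducible polynomial. All elements of our subgroup have the eigenvalue $1$, so only the unipotent ones contribute. At a unipotent $g$ with $\dim\ker(g-I)=t$, the character equals $-\prod_{i=1}^{t-1}(1-2^i)$.

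The group $\SL_3(\Z/2\Z)$ has $1$, $21$ and $42$ unipotent elements with $g-I$ of rank $0$, $1$ and $2$ respectively. Adjoining the translation part, we find that our subgroup has $1$, $49$, $294$ and $168$ unipotent elements with $g-I$ of rank $0$, $1$, $2$ and $3$. The sum of the character over the subgroup is therefore
\[
9765-49\cdot315+294\cdot21-168\cdot3=0 .
\]

\end{document}
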